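\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\mon}{\mathrm{mon}}

\begin{document}

\title{Toroidalization Preserving the Flat Toroidal Locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero, every dominant morphism of nonsingular varieties can be made toroidal by blowups of nonsingular centers, without any change over the open set where it is already flat and toroidal. Where it is toroidal but not flat, blowups of strata suffice. For proper morphisms we determine exactly where these can be unavoidable.
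\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\varphi:X\to Y$ be a dominant morphism of nonsingular varieties. A \emph{toroidalization} of $\varphi$ is a commutative diagram
\begin{equation}\label{CD}
\begin{CD}
\widetilde X @>\widetilde\varphi>> \widetilde Y\\
@V\lambda VV @VV\pi V\\
X @>\varphi>> Y
\end{CD}
\end{equation}
in which $\lambda$ and $\pi$ are sequences of blowups with nonsingular centers and $\widetilde\varphi$ is toroidal. The toroidalization problem \cite[Problem 6.2.1]{AKMW} asks whether such a diagram exists, and whether it can preserve an open set where $\varphi$ is already toroidal. The second question is the analogue for morphisms of resolution preserving the normal crossings or toroidal locus of a variety \cite{Sz,BDMV,W2}. We answer it in all dimensions, for open subsets of the target.

Toroidalizations were constructed by Cutkosky when $\dim X\leqslant3$ \cite{C2,C3}, and local versions hold in any dimension \cite{C1,BB}. Extending work of Hanumanthu \cite{Ha}, Ahmadian \cite[Theorem 1.2]{A} toroidalized all \emph{locally toroidal} morphisms. These are the morphisms which restrict to toroidal morphisms $U_\alpha\to V_\alpha$ on finite open covers of $X$ and $Y$. That construction resolves the union of all the local divisors, so it may blow up $Y$ even where $\varphi$ is smooth.

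If $\lambda$ and $\pi$ may be arbitrary modifications, a toroidal model exists by Abramovich and Karu \cite{AK}. Abramovich, Temkin and W{\l}odarczyk \cite{ATW1} construct logarithmically smooth models whose base undergoes only a logarithmic blowup over the good locus, and they note that one would like to avoid this blowup too. For proper integral morphisms, \cite{ATW2} obtains such control in the step that modifies the base. These constructions do not give sequences of blowups with nonsingular centers.

We work with quasi-projective varieties over an algebraically closed field of characteristic zero. A dominant morphism of nonsingular varieties is \emph{toroidal} with respect to simple normal crossings (SNC) divisors $E$ and $D=\varphi^{-1}(E)$ if it is formally isomorphic at each point to a toric morphism, with $D$ and $E$ corresponding to the toric boundaries. A \emph{stratum} of an SNC divisor is an irreducible component of an intersection of its components.

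\begin{Definition}\label{DefN}
Suppose that $\varphi$ is toroidal over a nonempty open set $V\subset Y$, with respect to $E\subset V$ and $D=\varphi^{-1}(E)$. A component $F$ of $D$ is \textbf{contracted} if the closure $Z_F$ of $\varphi(F)$ in $Y$ has codimension at least two. We write $N$ for the union of the sets $Z_F\cap V$, where $F$ is contracted and $Z_F\not\subset V$.
\end{Definition}

The morphism is flat over $V$ exactly when no component is contracted (Lemma \ref{TF}). Thus $N$ is empty in the flat case, and also whenever $\dim Y\leqslant2$.

\begin{Theorem}\label{Main}
Let $\varphi:X\to Y$ be a dominant morphism of nonsingular varieties, and let $V,E,N$ be as in Definition \ref{DefN}. Then $\varphi$ has a toroidalization \eqref{CD}, with respect to $\widetilde E=\pi^{-1}(E\cup(Y\setminus V))$, such that:
\begin{enumerate}
\item $\lambda$ and $\pi$ are isomorphisms over $V\setminus N$;
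\item over $V$, they are sequences of blowups of strata.
\end{enumerate}
\end{Theorem}

Nothing is assumed about $\varphi$ outside $V$, and some $V$ always exists by generic smoothness. Hence the theorem also removes the hypothesis of local toroidality from \cite{A}.

\begin{Corollary}\label{Cor}
There is a largest open subset of $Y$ over which $\varphi$ is flat and toroidal, and $\varphi$ has a toroidalization which is an isomorphism over this subset.
\end{Corollary}

For example, a proper flat toroidal morphism, such as a semistable family, extends unchanged to a toroidal morphism of nonsingular projective varieties. The next theorem shows that $N$ cannot be made smaller, and that without flatness the second question has a negative answer.

\begin{Theorem}\label{Sharp}
Consider diagrams \eqref{CD} in which $\widetilde\varphi$ is a toroidal morphism of nonsingular varieties and $\lambda,\pi$ are arbitrary proper birational morphisms.
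\begin{enumerate}
\item Let $\varphi,V,E,N$ be as in Definition \ref{DefN}, with $\varphi$ proper. After a suitable sequence of blowups of points of $X$ over $Y\setminus V$, there is no such diagram in which $\widetilde E\supset\pi^{-1}(E\cup(Y\setminus V))$ and $\pi$ is an isomorphism near a point of $N$.
\item There are a projective, birational, locally toroidal morphism $X\to\mathbb P^3$ and a point $q$ with the following properties. The morphism is toroidal over $\mathbb P^3\setminus\{q\}$, but in no such diagram, whatever its divisors, is $\pi$ an isomorphism over $\mathbb P^3\setminus\{q\}$.
\end{enumerate}
\end{Theorem}

Several ideas in the proof are borrowed. We treat one coordinate of the target at a time, as in \cite{BB}, and we prepare the source before blowing up the target, as in \cite{C2}. Principalization by relative logarithmic derivations comes from \cite{BB,ATW1}; see also \cite{ABTW}. Invariant ideals are made monomial by a base change in \cite{ATW1}, and by flattening in \cite{ATW2}. The ideal $I^+$ of Proposition \ref{RP} is a version of W{\l}odarczyk's homogenized ideal \cite{W1}. Our construction involves choices, and we do not claim that it is functorial.

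Section \ref{S2} sets up the language, Section \ref{S3} develops the tools, and Section \ref{S4} proves the results above.

\section{Toroidal Morphisms and Logarithmic Forms}\label{S2}

\subsection{Pairs}
A \emph{pair} is a nonsingular variety $X$ with a reduced SNC divisor $D_X$. We write $\Omega_X$ for $\Omega^1_X(\log D_X)$, $\Theta_X$ for its dual, and $\Omega_X(p)$ for its fiber at a closed point $p$. The letters $u_1,\dots,u_n$ denote local equations of the components of $D_X$ through $p$. Functions $x_1,\dots,x_c$ vanishing at $p$ are \emph{free} at $p$ if the $dx_i$ are independent in $\Omega_X(p)$. Equivalently, $(u,x)$ is part of a regular system of parameters.

A \emph{monomial} is a unit times a product of powers of the $u_j$. An ideal is \emph{monomial} if it is locally generated by monomials; an invertible ideal with zeros in $D_X$ is an example. The monomial ideals are exactly those preserved by $\Theta_X$, as one sees by applying $u_j\partial_{u_j}$ and $\partial_{x_i}$ in the completed local rings. We let $I^{\mon}$ be the smallest monomial ideal containing $I$. It is generated by $I$ and its iterated derivatives under $\Theta_X$.

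A \emph{morphism of pairs} is a dominant morphism $f:X\to Y$ with $f^{-1}(D_Y)\subset D_X$. We regard ideals, forms and vector fields as rational objects and omit pullback signs. Thus $\Omega_Y\subset\Omega_X$, and we put $\Omega_{X/Y}=\Omega_X/\Omega_Y$. The morphism is \emph{log smooth} at $p$ if $\Omega_{X/Y}$ is free at $p$, that is, if $\Omega_Y(f(p))\to\Omega_X(p)$ is injective.

\subsection{Toroidal Forms}
The following is standard; compare \cite[Theorem 2.7]{A}.

\begin{Lemma}\label{TF}
Let $f:X\to Y$ be a morphism of pairs.
\begin{enumerate}
\item If $D_X=f^{-1}(D_Y)$, then $f$ is toroidal if and only if it is log smooth.
\item Let $f$ be log smooth. Then each component of $D_X$ dominates $Y$ or a stratum of $D_Y$. Moreover, $f$ is flat at $p$ if and only if no component of $D_X$ through $p$ maps into two components of $D_Y$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Dominant toric morphisms are log smooth in characteristic zero. Conversely, let $f$ be log smooth at $p$, and let $y_1,\dots,y_m$ be parameters at $f(p)$ with $D_Y=V(y_1\cdots y_\ell)$. Write $y_i=\delta_iu^{a_i}$ for $i\leqslant\ell$, with units $\delta_i$. Reorder so that $a_1,\dots,a_r$ is a basis of the span of the $a_i$. Multiplying the $u_j$ by roots of units, we may assume \'etale locally that $\delta_1=\dots=\delta_r=1$. Log smoothness then implies that the functions $\delta_i-\delta_i(p)$, $r<i\leqslant\ell$, and $y_i$, $i>\ell$, are free. Calling them $x_i$, we obtain
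\begin{equation}\label{form}
y_i=\begin{cases}u^{a_i},& i\leqslant r,\\ u^{a_i}(x_i+\alpha_i),& r<i\leqslant\ell,\\ x_i,&\ell<i\leqslant m,\end{cases}
\end{equation}
with $\alpha_i\ne0$. This is the germ of a toric morphism, which proves (1).

The first claim of (2) is read off from \eqref{form} at a general point of the component. If some $u_j$ divides two of the $y_i$, then a divisor maps into codimension two, and $f$ is not flat at $p$. Otherwise the $a_i$ have disjoint supports. Then $r=\ell$ and the fiber through $p$ has codimension $m$, so $f$ is flat at $p$.
\end{proof}

\subsection{Markings}
We record where blowing up is allowed. Arbitrary centers will be allowed in a divisor $B$, and strata in a larger divisor $T$.

\begin{Definition}
A \textbf{marking} of a pair consists of unions of components $B\subset T\subset D_X$. An ideal is \textbf{permissible} if it is trivial off $T$ and monomial off $B$.

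A morphism of marked pairs $f:X\to Y$ is \textbf{marked} if $T_X=f^{-1}(T_Y)$, $B_X=f^{-1}(B_Y)$, and $f$ is log smooth off $B_X$. When $Y$ is a curve we do not require $B_X=f^{-1}(B_Y)$. A marked morphism is \textbf{good} if it is flat off $T_X$.
\end{Definition}

Permissible ideals pull back to permissible ideals under marked morphisms; note that on a curve they are all monomial. A marked morphism to a curve is log smooth everywhere. Indeed, if $t$ is a local equation of $T_Y$, then $d\log t$ has a nonzero residue at each point of $T_X$.

\section{Resolution Techniques}\label{S3}

From now on all pairs are marked, unless we say otherwise.

\subsection{Principalization and Lifting}
We use Hironaka's theorem in its functorial form \cite[Theorem 3.69]{Ko}, \cite[Theorem 2.4.1]{W1}.

\begin{Theorem}\label{Hir}
Let $I=I_0$ be a nonzero ideal on a nonsingular variety with an ordered SNC divisor. There is a finite sequence of blowups with nonsingular centers $C_i\subset V(I_i)$, having SNC with the total divisor, such that the last $I_i$ is trivial. Here $I_{i+1}$ is the pullback of $I_i$ divided by the exceptional ideal. Up to empty blowups, the sequence commutes with smooth morphisms.
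\end{Theorem}

Suppose that near a point $I$ is generated by products of the $u_j$ and of free functions $x_i$. Then $I$ is the pullback of a torus invariant ideal under the smooth map $(u,x)$ to an affine space. By functoriality, the centers come from unions of orbit closures. In particular, for a monomial ideal they are disjoint unions of strata.

The \emph{standard principalization} of $I$ is obtained by applying Theorem \ref{Hir} first to $I^{\mon}$, and then to the pullback of $I$ divided by that of $I^{\mon}$. A \emph{tower} is a composite of standard principalizations of permissible ideals. The divisors $D,T,B$ are replaced by their preimages. The centers of a tower lie in $T$, and off $B$ they are unions of strata, so their ideals are permissible.

An ideal $I$ on an open set $X^\circ\subset X$ extends to the ideal $\bar I$ of all functions whose restriction lies in $I$. If $U\subset X$ is open and $I$ is monomial on $U\cap X^\circ$, then $\bar I$ is preserved by $\Theta_X$ on $U$, so it is monomial on $U$. Hence permissible ideals extend to permissible ideals, and \emph{every tower over $X^\circ$ extends to a tower over $X$}.

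If an ideal $I$ has become invertible, with local generator $e$, then $I^{-1}dI$ denotes the module generated by the forms $dg/e$, $g\in I$. These forms are logarithmic when $e$ is a monomial, because
\begin{equation}\label{Leib}
dg/e=d(g/e)+(g/e)\,d\log e .
\end{equation}

\begin{Definition}
An ideal $J$ is \textbf{simple} if near each point $J=q\,(x_1,\dots,x_c)+\fn$, where $c\geqslant0$, the $x_i$ are free, $q$ is a monomial and $\fn$ is a monomial ideal. An ideal is \textbf{subordinate} to $J$ if near each point it is either monomial or of the form $\nu^{-1}J+\fn'$, where $\nu$ is a monomial dividing $J$ and $\fn'$ is a monomial ideal, possibly zero. We apply these terms to centers through their ideals.
\end{Definition}

\begin{Lemma}\label{Simple}
Let $I$ be a permissible ideal subordinate to a simple ideal $J$, and let $X'\to X$ be its standard principalization. Then the pullback of $J$ stays simple, every center is subordinate to it, and $\Omega_{X'}=\Omega_X+I^{-1}dI$.
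\end{Lemma}

\begin{proof}
Consider first the blowup $X_1$ of $V(x_1,\dots,x_c,u_1,\dots,u_a)$, where $a\geqslant1$, with exceptional ideal $(e)$. Then
\begin{equation}\label{one}
\Omega_{X_1}=\Omega_X+\sum_i\cO_{X_1}\,dx_i/e .
\end{equation}
Indeed, the right side lies in the left by \eqref{Leib}. The determinants agree, since $K_{X_1}+D_{X_1}$ exceeds the pullback of $K_X+D_X$ by $c$ times the exceptional divisor. Thus the $x_i/e$ are free wherever they all vanish. For $c=0$ we see that blowing up a stratum does not change $\Omega$, and keeps free functions free.

This settles the lemma where $I$ is monomial. Elsewhere write $J=q(x)+\fn$ and $I=q'(x)+\fn'$, with the same $x$. Then $I^{\mon}=(q')+\fn'$ is principalized by blowups of strata. After division by it, $I$ is locally trivial or of the form $(x)+\fn''$.

In the latter case the next center comes from an orbit closure and lies in $V(x)\cap T$. Its ideal is therefore $(x,u_1,\dots,u_a)$ with $a\geqslant1$. This is the sum of the current transform of $I$ and a monomial ideal, so it is subordinate to $J$. After the blowup, the pullback of $J$ and the transform of $I$ have the same forms, with $x/e$ in place of $x$, at the points where all $x_i/e$ vanish. At the other points the first is monomial and the second is trivial. So the argument repeats. The formula for $\Omega_{X'}$ follows from \eqref{one} and \eqref{Leib} by induction.
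\end{proof}

Let $f:X\to Y$ be marked, and let $Y'\to Y$ be a sequence of blowups whose centers are nonsingular, have SNC with the boundary, and have permissible ideals. We \emph{lift} it by applying the standard principalization to the pullback of each center in turn. This gives a tower $X'\to X$ and a morphism $f':X'\to Y'$. Part (2) of the next lemma is a form of \cite[Lemma 4.1]{A}.

\begin{Lemma}\label{Lift}
\begin{enumerate}
\item If all centers of $Y'\to Y$ are subordinate to an ideal $J$, and $J\cO_X$ is simple, then all centers of the lift are subordinate to $J$, and $\Omega_{X'}=\Omega_X+\Omega_{Y'}$.
\item Over an open subset of $X$ on which $f$ is log smooth, $f'$ is log smooth, $\Omega_{X'}=\Omega_X+\Omega_{Y'}$, and $\Omega_{X'/Y'}$ is the pullback of $\Omega_{X/Y}$.
\end{enumerate}
In particular $f'$ is marked, and it is good if $f$ is good.
\end{Lemma}

\begin{proof}
Consider one blowup, with ideal $I$. By \eqref{one}, $\Omega_{Y'}=\Omega_Y+I^{-1}dI$. In case (1), $I\cO_X$ is subordinate to $J\cO_X$. In case (2) it is simple, because free functions pull back to free functions. In both cases Lemma \ref{Simple} gives $\Omega_{X'}=\Omega_X+\Omega_{Y'}$. In case (1) it also gives the assertion on centers, and shows that $J\cO_{X'}$ is simple. In case (2), $\Omega_{X'/Y'}$ is a quotient of the pullback of the locally free sheaf $\Omega_{X/Y}$ and has the same generic rank, so the two coincide. We conclude by induction.
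\end{proof}

\subsection{Flattening}
Flatness off $T$ enters the proof through the next lemma. For a prime divisor $w$ on a normal variety, let $\Omega_w$ be the stalk of $\Omega^1(\log w)$ at its generic point. It contains $d\log g$ for every nonzero rational function $g$.

\begin{Lemma}\label{Flat}
Let $f:X\to Y$ be good, and let $Z\to X$ be the blowup of an ideal which is trivial off $B$. For a tower $Y'\to Y$, let $Z^\flat$ be the normalization of the component of $Z\times_YY'$ dominating $Z$. There is a permissible ideal $\fa$ on $Y$ with the following property. If $\fa\cO_{Y'}$ is invertible, then $\Omega_{Y'}$ spans a direct summand of $\Omega_w$ for every prime divisor $w$ of $Z^\flat$ lying over $T$.
\end{Lemma}

\begin{proof}
It suffices to ensure that the fibers of $Z^\flat\to Y'$ have dimension at most $\dim X-\dim Y$. Then $w$ dominates a component $w'$ of $T_{Y'}$. The logarithmic differential of an equation of $w'$ has nonzero residue along $w$, and $w\to w'$ is generically smooth, which gives the assertion. If $Y$ is a curve we take $\fa=\cO_Y$. So let $\dim Y\geqslant2$.

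\textbf{Step 1.} We flatten off $B$, where $Z=X$. At a point $p\notin B$ use the form \eqref{form}, and let $A$ be the matrix with rows $a_1,\dots,a_\ell$. Let $C\subset\mathbb R_{\geqslant0}^\ell$ be the cone spanned by some of the columns of $A$. Let $\rho$ be the sum of the coordinates which correspond to components of $T_Y$. A column on which $\rho$ vanishes corresponds to a component of $D_X$ not in $T_X$. By flatness off $T$ and Lemma \ref{TF}, it has at most one nonzero entry.

The cone $C$ is defined by finitely many inequalities $\beta\leqslant\gamma$, where $\beta,\gamma$ are linear forms with coefficients in $\mathbb N$ and disjoint supports. By the last remark, $\beta$ vanishes on each generator of $C$ on which $\rho$ vanishes. So $\beta\leqslant k\rho$ on $C$ for large $k$, and $C$ is defined in the orthant by the equations
\[
\beta-\min(\beta,\gamma,k\rho)=0 .
\]
The ideal $(y^\beta,y^\gamma,y^{k\rho})$ extends to a monomial ideal on $Y$, trivial off $T$, if we replace each $y_i$ by the ideal of its component. Finitely many such ideals serve for all $p$ and $C$. Let $Y_1\to Y$ principalize their product.

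On each cone $\tau$ of the resulting subdivision of the orthant, the functions $\beta-\min(\beta,\gamma,k\rho)$ are linear and nonnegative. Hence $C\cap\tau$ is a face of $\tau$. Let $Z_1$ be the variety $Z^\flat$ for the tower $Y_1$. \'Etale locally over $p$, it is toric with cones $\sigma\cap A^{-1}\tau$, where $\sigma$ is a face of $\mathbb R^n_{\geqslant0}$. Such a cone maps onto $A\sigma\cap\tau$, which is a cone of the subdivision. A dominant toric morphism with nonsingular target which maps cones onto cones is flat \cite[Lemma 4.1 and Remark 4.6]{AK}. So $Z_1\to Y_1$ is flat off $B$.

\textbf{Step 2.} By \cite[Th\'eor\`eme 5.2.2]{RG}, there is an ideal $\fb$ on $Y_1$, trivial off $B$, such that the strict transform $Z_2$ of $Z_1$ is flat over the blowup $Y_2$ of $\fb$. Choose an effective divisor $G$ on $Y_1$, supported in $T$, with $-G$ ample over $Y$. For large $k$, the ideals $\cO(-kG)$ and $\fb\cO(-kG)$ are generated by their direct images $\fa_0,\fa_1\subset\cO_Y$, and $Y_1$ is the blowup of $\fa_0$. Both $\fa_i$ are trivial off $T$. They are preserved by $\Theta_Y$ off $B$, since $\Theta_Y$ lifts to $\Theta_{Y_1}$. So $\fa=\fa_0\fa_1$ is permissible.

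If $\fa\cO_{Y'}$ is invertible, then $Y'$ maps to $Y_2$, and $Z^\flat$ is finite over the flat $Y'$-scheme $Z_2\times_{Y_2}Y'$. This bounds the dimension of its fibers.
\end{proof}

\subsection{Relative Principalization}
For the rest of this section, $X\to S$ is a good morphism which is log smooth everywhere. Let $\cF\subset\Theta_X$ be the dual of $\Omega_{X/S}$, and let $r$ be its rank. It is closed under the Lie bracket.

In Section \ref{S4} the blowups of $X$ and $S$ will be dictated by a larger diagram. We therefore prescribe only their effect on forms.

\begin{Definition}\label{Move}
A \textbf{relative center} is a permissible ideal $J$ on $X$ which near each $p\in V(J)$ equals $(x_1,\dots,x_c)+\fn$, where $\fn$ is monomial and the $dx_i$ are independent in $\Omega_{X/S}(p)$.

A \textbf{move} consists in naming either a permissible ideal $\fa$ on $S$ or a relative center $J$; the other is taken to be the unit ideal. An \textbf{outcome} of the move is a morphism $X'\to S'$ over $X\to S$, where $X'\to X$ and $S'\to S$ are towers making $J$ and $\fa$ invertible, such that
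\[
\Omega_{X'}=\Omega_X+\Omega_{S'}+J^{-1}dJ .
\]
We say that a goal \textbf{can be achieved} if there is a rule for naming successive moves which reaches it after finitely many moves, whatever outcomes are supplied.
\end{Definition}

Given $x_1,\dots,x_c$ as above, we always let $\xi_1,\dots,\xi_r$ be a local basis of $\cF$ with $\xi_i(x_j)=\delta_{ij}$. In an outcome, write $J\cO_{X'}=(e)$. Then $\Omega_{X'/S'}$ is generated by the $dx_i/e$ and $r-c$ further forms, so it is free on them. Hence $X'\to S'$ is again good and log smooth, and the new sheaf $\cF'$ has the basis
\begin{equation}\label{basis}
e\xi_1,\dots,e\xi_c,\ \xi_{c+1},\dots,\xi_r .
\end{equation}
Thus $\cF$ can only shrink, and it is unchanged exactly over the points where $J$ is monomial. We say that a local section of $\cF$ \emph{survives} some moves if it is a section of the resulting $\cF'$. A section which preserves $J$ survives the move $J$.

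An ideal $I$ has \emph{rank at least $c$} if near each $p\in V(I)$ it contains functions $x_1,\dots,x_c$ whose differentials are independent in $\Omega_{X/S}(p)$. With $c$ understood, let $\partial I$ be the ideal generated by $I$ and the determinants $\det(\eta_i(g_j))$ of size $c+1$, where $\eta_i\in\cF$ and $g_j\in I$. By the Leibniz rule, a section of $\cF$ which preserves $I$ also preserves $\partial I$. Locally,
\[
\partial I=I+\sum_{k>c}\cO_X\,\xi_k(I).
\]
The subvariety $H=V(x_1,\dots,x_c)$ is a pair, log smooth over $S$, and good over $S$ by Lemma \ref{TF}. The $\xi_k$ with $k>c$ restrict to a basis of the corresponding sheaf $\cF_H$.

\begin{Lemma}\label{Mono}
Let $I$ be trivial off $B$ and of rank at least $c$, with $\partial I=I$. By moves which leave $\cF$ unchanged, we can achieve that $I=(x_1,\dots,x_c,\mu)$ near each point of $V(I)$, with $\mu$ a monomial.
\end{Lemma}

\begin{proof}
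Cover $V(I)$ by finitely many open sets carrying an irreducible $H$ as above. On each $H$, the ideal $Q=I\cO_H$ is preserved by $\cF_H$. Let $Z$ be its blowup, and name the product of the ideals given by Lemma \ref{Flat} for the maps $Z\to H\to S$. In the outcome, the preimage $H'$ of $H$ is a pair with $\Omega_{H'}=\Omega_H+\Omega_{S'}$. We claim that $M=(Q\cO_{H'})^{\mon}$ is integral over $Q\cO_{H'}$.

A section $\xi$ of $\cF_H$ preserves $Q$ and kills the function field of $S$. So it acts on the main component of $Z\times_SS'$. It acts on $Z^\flat$ too, since in characteristic zero derivations extend to normalizations \cite{Se}. Let $w$ be a prime divisor of $Z^\flat$ over $T$. As $\xi$ kills an equation of $T_{S'}$, which vanishes along $w$, it is logarithmic along $w$. Thus $\cF_H$ lies in the dual of $\Omega_w/\Omega_{S'}$. This module is free by Lemma \ref{Flat} and contains $\Omega_{H/S}$. Therefore $\Omega_w=\Omega_H+\Omega_{S'}$.

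Let $q$ be a local generator of $Q\cO_{Z^\flat}$. For $g\in Q$, the form $dg/q$ lies in each such $\Omega_w$ by \eqref{Leib}, and off $T$ it lies in $\Omega_H$. By normality it is a section of the locally free sheaf $\Omega_H+\Omega_{S'}$ on $Z^\flat$. Every valuation $v$ with a center on $H'$ has a center on $Z^\flat$, so
\begin{equation}\label{val}
v(\eta(g))\geqslant v(Q)\qquad\text{for }\eta\in\Theta_{H'},\ g\in Q\cO_{H'} .
\end{equation}

To prove the claim we may principalize $M$, since this changes neither $\Omega_{H'}$ nor the formation of $M$. Then $M=(\mu)$ and $Q\cO_{H'}=\mu Q_0$, where $Q_0^{\mon}$ is trivial, and \eqref{val} holds for $Q_0$. Suppose $p\in V(Q_0)$, and take parameters $(u,z)$ at $p$. Since $Q_0^{\mon}$ is trivial, the order $d\geqslant1$ of $Q_0$ modulo $(u_1,\dots,u_n)$ is finite. Let $v$ be the monomial valuation with $v(u_j)=d$ and $v(z_i)=1$. Then $v(Q_0)=d$, while some $\partial g/\partial z_i$ with $g\in Q_0$ has value $d-1$. This contradicts \eqref{val}. So $Q_0$ is trivial, and the claim follows.

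Locally, $M$ is the restriction of a monomial ideal of $X'$. Adding a high power of the ideal of $T$, we may take this ideal to be trivial off $T$. Name the product of finitely many such ideals, enough to cover all the $H'$. In the outcome the pullback of $M$ is invertible. It contains that of $Q$ and is integral over it, so the two are equal.
\end{proof}

\begin{Proposition}\label{RP}
For any permissible ideal $I$ on $X$, we can achieve that $I$ is invertible and that every local section of $\cF$ preserving $I$ survives.
\end{Proposition}

\begin{proof}
After naming $I^{\mon}$ and dividing by it, we may assume that $I$ is trivial off $B$. The auxiliary ideals below then have the same property.

We begin with a remark. Let $I$ have rank at least $c$. Suppose that after some moves an ideal $K\supset I$ has become $(e)$, and that the sections of $K\cF$ have survived. Then $(e\xi_i)(x_j/e)\equiv\delta_{ij}$ modulo $x_j/e$, so $I/e$ has rank at least $c$. A section $\zeta$ of $\cF'$ which kills $x_1,\dots,x_c$ preserves $(e)$ and is tangent to $V(x/e)$. Therefore
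\begin{equation}\label{der}
\zeta(eL)\subset e\,\partial L\qquad\text{for every ideal }L\supset I/e .
\end{equation}

Say that $I$ has \emph{type $(c,s)$} if it has rank at least $c$, and if at each $p\in V(I)$ the sections preserving $I$ span a subspace of $\cF(p)$ of dimension at least $s$. This subspace annihilates the $dx_i$, so $I$ is trivial if $c+s>r$. Every ideal has type $(0,0)$. We argue by descending induction on $c+s$. Note that surviving sections which are independent in $\cF(p)$ remain independent in $\cF'(p')$ for $p'$ over $p$, since there is a map $\cF'(p')\to\cF(p)$.

\textbf{Step 1.} Let $I$ have type $(c,s)$. The chain $\partial^iI$ stabilizes at some $J=\partial^dI$. Apply Lemma \ref{Mono} to $J$ and then name $J$, so that $J$ becomes $(e)$. The sections preserving $J$ survive. They include those preserving $I$, those of $J\cF$, and the $\xi_k$ with $k>c$. So $I/e$ has type $(c,s)$, and \eqref{der} gives $\partial^iI\subset e\,\partial^i(I/e)$ for all $i$. We may therefore assume that $\partial^dI=\cO_X$. For such ideals we use a second induction, on $d$. The case $d=0$ is trivial.

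\textbf{Step 2.} Let $d\geqslant1$, and put
\[
\fc=\partial^{d-1}I,\qquad I^+=\sum_{i=0}^{d-1}\fc^i\,\partial^iI .
\]
Then $I+\fc^d\subset I^+\subset\fc$. Sections preserving $I$ preserve $\fc$ and $I^+$. So do the sections $g\xi_k$ with $g\in\fc$ and $k>c$. Indeed, they map $\fc^i\partial^iI$ into $\fc^i\partial^iI+\fc^{i+1}\partial^{i+1}I$, and $\fc^d\partial^dI=\fc^d\subset I^+$.

Since $\partial\fc=\cO_X$, near each $p\in V(\fc)$ there are $z\in\fc$ and $k>c$ such that $\xi_k(z)$ is a unit. So $\fc$ has type $(c+1,s)$, and by induction we can achieve $\fc=(e)$.

Let $p'$ lie over $p\in V(\fc)$. The section $e\xi_k$ of $\cF'$ takes a unit value on the logarithmic form $dz/e$, so it is nonzero in $\cF'(p')$. It maps to zero in $\cF(p)$. Hence it is independent of any $s$ sections which preserve $I$ and are independent in $\cF(p)$. Thus $I^+/e$ has type $(c,s+1)$. By induction we can achieve $I^+=(e^+)$, in such a way that the sections preserving $I$, the sections $g\xi_k$, and the sections of $e^+\cF$ all survive.

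\textbf{Step 3.} The ideal $I'=I/e^+$ has type $(c,s)$. We claim that $\fc^i\partial^iI\subset e^+\partial^iI'$ for all $i$. This is clear for $i=0$. For $g\in\fc$, $a\in\fc^i$, $b\in\partial^iI$ and $k>c$ we have
\begin{equation}\label{trick}
ga\,\xi_k(b)=(g\xi_k)(ab)-(g\xi_k)(a)\,b,\qquad (g\xi_k)(a)\in\fc^i .
\end{equation}
So the inductive step follows from \eqref{der}. Summing over $i\leqslant d-1$ gives $(e^+)\subset e^+\partial^{d-1}I'$. Hence $\partial^{d-1}I'$ is trivial, and the induction on $d$ finishes the proof.
\end{proof}

\subsection{Prepared Forms}
Let $\mathcal L\subset\Omega_{X/S}$ be an invertible subsheaf which is a subbundle off $B$ and is locally generated by the class of a closed form $\omega$. Let $\Delta$ be the ideal $\omega(\cF)$. After each move we pull back $\mathcal L$ and recompute $\Delta$ from the new $\cF$.

\begin{Proposition}\label{Prep}
We can achieve that $\Delta$ is invertible, naming only relative centers which are monomial over the open set where $\Delta$ is initially trivial.
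\end{Proposition}

\begin{proof}
In this proof $\partial$ is taken with $c=0$. Let $K$ be zero or an invertible monomial ideal, and put
\[
I=\Delta+K,\qquad\cG=\{\xi\in\cF:\ \omega(\xi)\in K\}.
\]
Let $W$ be the locus where $I$ is not invertible, and suppose that $\cG$ spans a subspace of dimension at least $s$ in $\cF(p)$ for each $p\in W$. We show that \emph{we can achieve that $\Delta+K$ is invertible, that $\cG$ survives, and that $\cF$ is unchanged off $W$}. By \eqref{basis}, the case $K=0$, $s=0$ gives the proposition. We use descending induction on $s$. If $s>r$, then $W$ is empty.

The ideal $I$ is trivial off $B$. By Lemma \ref{Mono} we may assume that $\partial^dI=(\mu)$ is invertible for some $d$. We use a second induction on $d$, the case $d=0$ being trivial. For $d\geqslant1$ put
\[
\fc=\mu^{-1}\partial^{d-1}I,\qquad K^+=K+\sum_{i=0}^{d-1}\fc^{i+1}\partial^iI .
\]
Then $\partial\fc=\cO_X$ and $V(\fc)\subset W$. Off $V(\fc)$ we have $K^+=\Delta+K^+=(\mu)$.

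Since $\omega$ is closed and $K$ is preserved by $\cF$, for $\xi\in\cG$ and $\eta\in\cF$ we have
\[
\xi(\omega(\eta))=\eta(\omega(\xi))+\omega([\xi,\eta])\in I .
\]
So $\cG$ preserves $I$, and hence $\fc$ and $K^+$. The sections of $\fc\cF$ also preserve $\fc$ and $K^+$, because $\fc^{d+1}\partial^dI=\fc^d\partial^{d-1}I$. Apply Proposition \ref{RP} to the product $\fc K^+$. Both factors become invertible, $\cG+\fc\cF$ survives, and $\cF$ is unchanged off $V(\fc)$.

The form $\omega$ maps $\cG+\fc\cF$ into $K^+$. As in Step 2 of the previous proof, these sections span a subspace of dimension at least $s+1$ at each point over $V(\fc)$. By induction on $s$, applied to $K^+$, we can achieve that $\Delta'+K^+$ is invertible, where $\Delta'$ is the new value of $\Delta$. Again $\cG+\fc\cF$ survives and $\cF$ is unchanged off $V(\fc)$.

Put $I'=\Delta'+K$. As $\fc\cF$ survives, $\fc I\subset I'$, and \eqref{trick} gives $\fc^{i+1}\partial^iI\subset\partial^iI'$ for all $i$. Thus $\Delta'+K^+\subset\partial^{d-1}I'$. The left side is a monomial ideal containing $I'$, so equality holds. Hence $\partial^{d-1}I'$ is invertible. The hypothesis on $s$ still holds for $K$, so the induction on $d$ applies.
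\end{proof}

\section{Main Results}\label{S4}

A \emph{flag} on a pair $S_m$ of dimension $m$ is a chain of good morphisms $S_m\to S_{m-1}\to\dots\to S_1$ with $\dim S_j=j$. It is \emph{log smooth} if all these morphisms are.

\begin{Lemma}\label{Local}
Let $f:X\to Y$ be a marked morphism which is good over an open set $Y^\circ$ carrying a log smooth flag. There are towers over $X$ and $Y$ such that the induced map is a morphism, is log smooth over $Y^\circ$, and is log smooth above every point at which $f$ is log smooth.
\end{Lemma}

\begin{proof}
Let $U$ be the log smooth locus of $f$, and let $X^\circ=f^{-1}(Y^\circ)$. We keep these names for their preimages. Write the flag as $Y^\circ=S_m\to\dots\to S_1$. The morphism $X^\circ\to S_1$ is log smooth.

Suppose that $X^\circ\to S_j$ and the chain $S_m\to\dots\to S_j$ are log smooth for some $j<m$. We shall achieve the same for $j+1$, keeping $f$ log smooth on $U$. Put $S=S_j$ and $P=S_{j+1}$, and forget the part of the flag below $S$. We use two operations.

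\textbf{(I)} Given a permissible ideal on $S$ or on $P$, take its standard principalization. Lift it successively up the flag, extend the resulting tower from $Y^\circ$ to $Y$, and lift that to $X$. By Lemma \ref{Lift}(2), the morphisms of the flag along which we lift stay log smooth, and $f$ stays log smooth on $U$.

Suppose that the ideal is on $S$. The ideal of each successive center is simple on every $S_i$, $i\geqslant j$, and on $X^\circ$, since these are log smooth over $S$. Applying Lemma \ref{Lift}(1) at each level shows that the new $\Omega_{X^\circ}$ is the sum of the old one and the new $\Omega_S$. In particular $X^\circ\to S$ stays log smooth after each center. So (I) supplies an outcome of the move naming this ideal, both for $X^\circ\to S$ and for $P\to S$.

\textbf{(II)} Given a relative center $J$ for $X^\circ\to S$, take the standard principalization of its extension $\bar J$ to $X$. By Lemma \ref{Simple}, this supplies an outcome of the move $J$. If $J$ is monomial on $U\cap X^\circ$, then only strata are blown up over $U$, and $f$ stays log smooth there.

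\textbf{Step 1.} Apply Proposition \ref{Prep} to $X^\circ\to S$ and $\mathcal L=\Omega_{P/S}$, supplying outcomes by (I) and (II). This is legitimate: $\mathcal L$ is locally generated by a form $dy$ or $d\log y$, and under these operations $\Omega_{P/S}$ changes by pullback. The ideal $\Delta$ is trivial exactly where $X^\circ\to P$ is log smooth, and so it is trivial on $U\cap X^\circ$. Hence we may assume that $\Delta=(\mu)$ is invertible. Locally, a generator of $\Omega_{P/S}$ is then $\omega=\mu\theta$, where $\theta$ is part of a basis of $\Omega_{X^\circ/S}$.

\textbf{Step 2.} Let $\fa$ be the ideal on $P$ given by Lemma \ref{Flat} for $Z=X^\circ\to P$. We make it invertible by applying Proposition \ref{RP} to $P\to S$. Denote by $X'\to P'\to S'$ a later stage of the present $X^\circ\to P\to S$. We shall supply the outcomes so that at every stage
\begin{equation}\label{inv}
X'\to S'\text{ is log smooth, and }\ \Omega_{X'}=\Omega_{X^\circ}+\Omega_{P'} .
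\end{equation}
Write a generator of $\Omega_{P'/S'}$ as $\omega/\epsilon$, with $\epsilon$ a local function on $P'$. Then \eqref{inv} implies that
\begin{equation}\label{rel}
\Omega_{X'/S'}=\Omega_{X^\circ/S}+\cO_{X'}\,(\mu/\epsilon)\,\theta
\end{equation}
is locally free. So the fractional ideal $(1,\mu/\epsilon)$ is invertible, and near each point $\epsilon/\mu$ or $\mu/\epsilon$ is regular. Let $\Delta'$ be the ideal attached to $\Omega_{P'/S'}\subset\Omega_{X'/S'}$. It is trivial in the first case and equal to $(\mu/\epsilon)$ in the second. In particular it is invertible.

When an ideal on $S'$ is named, we use (I), which preserves \eqref{inv}.

Suppose that a relative center $J$ on $P'$ is named, and let $\cF'$ be the dual of $\Omega_{X'/S'}$. The ideal $J\cO_{X'}+\Delta'$ is trivial off $B$. It is preserved by $\cF'$, because $\Delta'$ is monomial and $\cF'$ maps $\cO_{P'}$ into $\Delta'$. By Lemma \ref{Mono} we make it invertible, equal to $(q)$, using (I) for ideals on $S'$ and (II) for monomial ideals. This preserves \eqref{inv} and both sheaves of relative forms, so $J$ is still a relative center.

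We claim that $J_1=q^{-1}J\cO_{X'}$ is a relative center. At a point $p\in V(J_1)$ we have $\Delta'=(q)$. Near the image of $p$, the ideal $J$ is either monomial or equal to $(z)+\fn$, where $dz$ generates $\Omega_{P'/S'}$. In the second case $\cF'(z)=(q)$. Since $z/q$ vanishes at $p$, \eqref{Leib} shows that $d(z/q)$ is nonzero in $\Omega_{X'/S'}(p)$. This proves the claim.

Now apply (I) to $J$. The ideal $J$ is simple on $P'$ and on the higher terms of the flag, and $J\cO_{X'}=qJ_1$ is simple too. By Lemmas \ref{Simple} and \ref{Lift}(1), the effect on both $\Omega_{P'}$ and $\Omega_{X'}$ is to add $J^{-1}dJ$. So we have supplied an outcome of the move $J$ for $P'\to S'$. By \eqref{Leib}, this last operation is also an outcome of the move $J_1$ for $X'\to S'$. Hence \eqref{inv} is preserved.

\textbf{Step 3.} At the end, $\fa\cO_{P'}$ is invertible. Let $Z^\flat$ be the normalized main component of $X^\circ\times_PP'$. The functions $\mu$ and $\epsilon$ are defined locally on $Z^\flat$ and are units off $T$. Let $w$ be a prime divisor of $Z^\flat$ over $T$. By Lemma \ref{Flat}, $\omega/\epsilon=(\mu/\epsilon)\theta$ is part of a basis of the free module $\Omega_w/\Omega_{S'}$. This module contains $\theta$, so $\epsilon/\mu$ has no pole along $w$.

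By normality, $\epsilon/\mu$ is regular on $Z^\flat$. It is then regular on $X'$, which maps to $Z^\flat$. By \eqref{rel}, $\Delta'$ is trivial, that is, $X'\to P'$ is log smooth.
\end{proof}

\begin{Lemma}\label{Straight}
For any flag $S_m\to\dots\to S_1$, there are towers over the $S_j$ which form a log smooth flag.
\end{Lemma}

\begin{proof}
We use induction on $m$, the case $m=1$ being trivial. Make the flag $S_{m-1}\to\dots\to S_1$ log smooth, and lift the tower over $S_{m-1}$ to $S_m$. Lemma \ref{Local} now gives towers such that $S_m'\to S_{m-1}'$ is log smooth. A tower is a good morphism, so $S_{m-1}'\to S_{m-2}\to\dots\to S_1$ is a flag. Make it log smooth by induction, and lift again. By Lemma \ref{Lift}(2), the top morphism stays log smooth.
\end{proof}

\begin{Theorem}\label{Marked}
Let $f:X\to Y$ be a marked morphism which is good over a neighborhood of $B_Y$. There are towers over $X$ and $Y$ such that the induced map is a log smooth morphism.
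\end{Theorem}

\begin{proof}
We may assume that $m=\dim Y\geqslant2$. Cover $B_Y$ by finitely many open sets $Y_\alpha$, over which $f$ is good, with \'etale maps to $\mathbb A^m$ under which $D,T,B$ come from unions of coordinate hyperplanes.

Each $Y_\alpha$ has a flag, constructed as follows. To map $\mathbb A^{j+1}$ to $\mathbb A^j$, forget a coordinate not belonging to $T$, if there is one. Otherwise replace two coordinates by their product. For $j\geqslant2$ we can, and do, choose these two so that both or neither belong to $B$. With the induced markings, these maps are good.

Treat the $Y_\alpha$ in turn. The preimage $Y^\circ$ of $Y_\alpha$ in the current model is a tower over $Y_\alpha$, so it has a flag. Make this flag log smooth by Lemma \ref{Straight}, extend the tower from $Y^\circ$ to $Y$, and lift it to $X$. Then apply Lemma \ref{Local}. The morphism becomes log smooth over $Y_\alpha$, and it remains log smooth wherever it was so. Initially it is log smooth off $B$, so at the end it is log smooth everywhere.
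\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We use \cite[Theorem 1.4]{BDMV}: the total transform of a reduced hypersurface in a nonsingular variety can be made SNC by blowups with nonsingular centers lying over its non-SNC locus.

Principalize the ideal of $Y\setminus V$, and apply this result to the union of the preimage of $Y\setminus V$ and the closure of $E$. Call the resulting SNC divisor $D_Y$. Principalize the pullbacks of the centers to $X$, so as to recover a morphism, and make the preimage $D_X$ of $D_Y$ SNC in the same way. All centers so far lie over $Y\setminus V$. Let $B$ be the preimage of $Y\setminus V$. We now have a morphism of pairs which is log smooth off $B$.

By Lemma \ref{TF}, the closure $\overline N$ of $N$ in the new target is a union of strata, so its ideal is monomial. Principalize it and lift to the source, using the provisional marking $T=D$. This blows up only strata lying over $\overline N$. Now let $T$ be the union of $B$ and the preimage of $\overline N$.

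By Lemma \ref{TF}, the points off $T$ where the morphism is not flat lie over the sets $Z_F$ with $F$ contracted and $Z_F\subset V$. The preimages of these sets are closed and do not meet $B$. So Theorem \ref{Marked} applies.

In the resulting diagram, the boundaries of $\widetilde Y$ and $\widetilde X$ are the preimages of $E\cup(Y\setminus V)$. Hence $\widetilde\varphi$ is toroidal by Lemma \ref{TF}. Every center lies over $N\cup(Y\setminus V)$, and over $V$ it is a disjoint union of strata. This gives (1) and (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Let $\varphi$ be flat and toroidal over $V$, with respect to $E$. In \eqref{form} we then have $r=\ell$, and the $a_i$ have disjoint supports. Let $\Sigma\subset Y$ be the closure of the set of critical values of $\varphi$.

If $u^{a_i}$ is not a single $u_j$, then the locus where all its variables vanish is critical and dominates the component $y_i=0$. So at every point over a component $y_i=0$ not contained in $\Sigma$, we have $y_i=u_j$ for some $j$. The morphism stays toroidal when such components and their preimages are deleted. As $\varphi$ is smooth over $V\setminus E$, what remains of $E$ is $\Sigma\cap V$.

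Thus the toroidal structures over different open sets $V$ can be chosen to agree, and $\varphi$ is flat and toroidal over their union. Apply Theorem \ref{Main} to this union, for which $N=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Sharp}]
(1) Let $F$ be contracted, with a point $q\in Z_F\setminus V$. By Lemma \ref{TF}, $Z_F$ lies in two components $E_1,E_2$ of the closure of $E$. Let $y_1,y_2$ be their equations near $q$, let $a_i$ be the order of $y_i$ along $F$, and put $g=y_1^{a_2}/y_2^{a_1}$.

The form \eqref{form} at a general point of $F$ shows that $(\varphi,g):F\dashrightarrow Z_F\times\mathbb A^1$ is dominant. So for a general constant $\gamma\ne0$, the locus in $F$ where $g$ is a unit on $X$ with value $\gamma$ dominates $Z_F$. By properness its closure has a point over $q$. Choose an irreducible curve $C$ through this point which lies generically in that locus, and choose a branch of $C$ there.

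Blow up the successive centers of this branch. After finitely many steps, its center $p$ lies on a single exceptional divisor, and on no strict transform of a zero or pole of $g$. Since $g=\gamma$ on $C$, the function $g$ is a unit at $p$, with value $\gamma$. Moreover $p$ lies on the strict transform of the closure of $F$. Blow up $p$ as well. Do this in turn for each $F$ contributing to $N$.

Suppose that we have a diagram for the new morphism in which $\pi$ is an isomorphism near a point of $N$. Then $\pi$ is an isomorphism over the generic point of one of these $Z_F$. So the strict transform $\widetilde F$ of the closure of $F$ maps into the strict transform $\widetilde E_1$ of $E_1$. Choose $\tilde p\in\widetilde F$ over $p$, and let $\tilde q=\widetilde\varphi(\tilde p)\in\widetilde E_1$.

The functions $y_1,y_2$ are monomials at $\tilde q$, and $d\log g$ has residue $a_2\ne0$ along $\widetilde E_1$. So $d\log g$ is nonzero in $\Omega_{\widetilde Y}(\tilde q)$. On the other hand, the maximal ideal of $p$ pulls back at $\tilde p$ to $(e)$, where $e$ is a monomial vanishing at $\tilde p$. As $g-\gamma\in(e)$, formula \eqref{Leib} gives $dg\in e\,\Omega_{\widetilde X}$. So $d\log g$ is zero in $\Omega_{\widetilde X}(\tilde p)$. This contradicts log smoothness.

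(2) Let $L\subset\mathbb P^3$ be a line and let $q\in L$. Blow up $L$, with exceptional divisor $F$. Then blow up three distinct points $p_1,p_2,p_3$ of the fiber of $F\to L$ over $q$, and call the result $X$. Over $\mathbb P^3\setminus\{q\}$, the morphism is toroidal with respect to two planes through $L$.

Let $U_i\subset X$ be the complement of the exceptional divisors over the two points other than $p_i$. Take two planes through $L$, one of which has strict transform through $p_i$, and a third plane meeting $L$ only at $q$. Then $L$ and $p_i$ are strata, so $U_i\to\mathbb P^3$ is toroidal. The $U_i$ cover $X$, so the morphism is locally toroidal.

Suppose that we have a diagram in which $\pi$ is an isomorphism over the generic point of $L$. The strict transform $\widetilde F$ maps onto the strict transform $\widetilde L$. Hence $\widetilde F$ is a boundary component, and $\widetilde L\cong L$ is a stratum by Lemma \ref{TF}. Choose parameters $z_1,z_2,z_3$ at the point of $\widetilde L$ over $q$, such that $\widetilde L=V(z_1,z_2)$ and $\widetilde E$ is $V(z_1z_2)$ or $V(z_1z_2z_3)$. Then $t=z_3|_L$ is a parameter of $L$ at $q$, and $g=(z_1/z_2)|_F$ is a coordinate on the generic fiber of the $\mathbb P^1$-bundle $F\to L$.

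By log smoothness, $d\log z_1\wedge d\log z_2\wedge d\log z_3$ generates $\det\Omega_{\widetilde X}$ if $V(z_3)\subset\widetilde E$, and otherwise it is $z_3^{-1}$ times a generator. Up to sign, its residue along $\widetilde F$ is
\[
\eta=d\log g\wedge d\log t .
\]
In both cases, $\eta$ has a pole along every curve of $\widetilde F$ lying over $q$.

The horizontal zeros and poles of $g$ on $F$ form two sections, so one of the three points $p_i$ lies on neither. At that point $g$ is a unit times a power of $t$, and $t\eta$ is regular. Therefore $\eta$ has no pole along the exceptional curve of the blowup of $F$ at $p_i$. But $\widetilde F$ dominates this blowup, and we have a contradiction.
\end{proof}

\end{document}
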